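\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\pr}{pr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{definition}{Definition}[section]
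\newtheorem{remark}{Remark}[section]

\title[Lattices glued along semialgebraic sets]{Heat kernel asymptotics on lattices glued along semialgebraic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a local limit theorem for graphs made of finitely many lattices, of any dimensions, glued along arbitrary semialgebraic sets. Lattices of equal dimension are assumed to have equal covariance, but there is no transience, uniformity or ``book-like'' hypothesis. The heat kernel is always asymptotic to $H(x,y)\,n^{-\alpha}(\log n)^{-\beta}$, and we compute both exponents from the geometry at infinity. For two copies of $\Z^3$ and one of $\Z^4$ glued along two crossing axes, $\alpha=3/2$ and $\beta=2-\sqrt2$. The exponents are not quasi-isometry invariants: adding diagonals to one of the lattices can change $\alpha$.
\end{abstract}

\maketitle

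\section{Introduction}

This article determines the large time behavior of the heat kernel on graphs built from finitely many lattices (``pages'') by gluing them along possibly infinite sets (``spines''). Dautenhahn and Saloff-Coste \cite{book} recently proved two-sided estimates for such graphs, and for more general pages, under three hypotheses. The graph must be book-like, which means that every page comes close to every point of the spine. The pages must be uniform domains. Finally, each page must be uniformly $S$-transient, so that the walk has a definite chance of never returning to the spine. For lattices glued along a sublattice, the last condition means codimension at least three, and the return probability then decays as it does in the smallest page. We remove all three hypotheses and obtain exact asymptotics. Our spines may be any semialgebraic sets: they can be curved, singular or solid, of any codimension, and they can cross or touch each other.

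A good example to have in mind is the following cross. Take two copies of $\Z^3$ and a copy of $\Z^4$, each with the lazy simple random walk (lazy SRW). Glue the two copies of $\Z^3$ along their $x_1$-axes, and glue the second of them to $\Z^4$ along the $x_2$-axis. Let $p(n,x,y)$ be the heat kernel of the resulting graph. Corollary \ref{coord} shows that there is a positive harmonic function $H$ such that
\begin{equation}\label{cross}
p(n,x,y)\sim\frac{H(x)H(y)}{n^{3/2}\,(\log n)^{2-\sqrt2}}\qquad(n\to\infty)
\end{equation}
for all vertices $x,y$. Here $\sim$ means that the ratio tends to $1$.

Our main result, Theorem \ref{main}, says that the answer always has this shape:
\begin{equation}\label{shape}
p(n,x,y)\sim\frac{H_1(x)H_1(y)+\dots+H_s(x)H_s(y)}{n^{\alpha}(\log n)^{\beta}},
\end{equation}
with $H_1,\dots,H_s$ positive and harmonic. It also gives the profile of $p(n,x,\cdot)$ at distance $\sqrt n$. The exponents arise as follows. Seen from far away, the spines become cones. In a page of dimension $d$, the parts of these cones of dimension at least $d-1$ are \emph{walls}. A wall shared with a page of the same dimension joins the two pages, and a wall shared with a larger page is absorbing. This divides the pages into finitely many \emph{chambers}. The exponent $\alpha$ is the least value of $d/2+\gamma$, where $\gamma$ is the degree of the positive homogeneous harmonic function of a chamber. The parts of dimension $d-2$ are \emph{seams}. They are invisible in the scaling limit, but in each dyadic interval of time they exchange or absorb a fraction of order $1/\log n$ of the heat. The rate is given by a finite resistor network that records the thickness of the spines and their orders of contact. The exponent $\beta$ is four times the least eigenvalue of a matrix built from these networks.

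For instance, if $\Z^3$ is glued to $\Z^4$ along the solid $\{x_1\ge0,\ x_2^2+x_3^2\le x_1^{2a}\}$, with $a\in(0,1)$ rational, then
\[p(n,x,y)\sim H(x)H(y)\,n^{-3/2}(\log n)^{-1/(1-a)}.\]
If $\Z^2$ is glued to $\Z^4$ along the two positive half-axes, then
\[p(n,x,y)\sim H(x)H(y)\,n^{-5/3}.\]

The study of heat kernels on glued spaces goes back to Grigor'yan and Saloff-Coste \cite{ends}, who treated manifolds glued over a compact set. Parabolic ends are studied by Grigor'yan, Ishiwata and Saloff-Coste \cite{GIS}, and Euclidean spaces of different dimensions joined at a point by Chen and Lou \cite{CL} and Ooi \cite{Ooi}. For unbounded gluing sets, the closest works are that of Grigor'yan and Ishiwata \cite{GI} on two copies of $\R^n$ joined along a surface of revolution, and the series \cite{trans,FK,book}. These papers prove estimates up to constants. Crosses are raised in \cite{FK,book} as the first examples beyond the book-like case, and \cite{book} also leaves open infinite spines with pages that are not uniformly $S$-transient.

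Exact asymptotics are known for a single page with an absorbing boundary. See Ba\~nuelos and Smits \cite{BS} for Brownian motion in a cone and Denisov and Wachtel \cite{DW} for random walks in a cone. Collet et al.\ \cite{multi} prove a formula like \eqref{shape}, with $\beta=0$, for finitely many cones attached to a bounded core. Powers of $\log n$ occur in the probability of avoiding a half-line in $\Z^3$ \cite{Lawler} and in the non-collision probability of planar walks \cite{CMP}. We allow killing on semialgebraic sets, since it costs nothing extra.

The possibility of transferring heat kernel estimates between quasi-isometric glued spaces, or of characterizing them by functional inequalities, is discussed in the introduction of \cite{book}. Our theorem shows that there can be no general transfer principle once transience is dropped. In the last example above, which is book-like, adding diagonals to $\Z^2$ turns $n^{-5/3}$ into $n^{-7/4}$ (Example \ref{diag}). So the answer must use finer information about the pages than the Harnack inequality and volume growth. We stress that our theorem does not contain that of \cite{book}: our pages are lattices, and we do not give bounds that are uniform in $x$ and $y$.

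The proof follows the walk through dyadic times in rescaled variables. This is the renormalization scheme of Bricmont, Kupiainen and Lin \cite{BKL}, a discrete form of the method of self-similar variables \cite{KZ}. The final iteration is a Levinson-type argument \cite{BL}. Two guiding ideas are also classical. A massive body acts as a Dirichlet condition on a thinner one attached to it \cite{KMM}, and removing a thin tube of codimension two shifts eigenvalues by the inverse of a logarithm \cite{CF}. The main new step is an expansion of the resolvent with a summable error, valid for all semialgebraic gluings (Theorem \ref{resolvent}).

Section \ref{setup} gives the definitions and hypotheses. Section \ref{geometry} describes walls and seams, and Section \ref{gluing} proves the resolvent expansion. The main theorem is stated and proved in Section \ref{general}. Section \ref{coordsec} treats coordinate sublattices, and Section \ref{further} contains further examples.

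\section{Notation and Set-up}\label{setup}

The letters $C,c$ denote positive constants that may change from line to line. We write $B(x,s)$ for a ball in $\R^N$ and $[A]_s$ for the $s$-neighborhood of $A\subset\R^N$.

\subsection{Random walks on glued lattices}

Let $I$ be a finite set with $0\notin I$. For each $i\in I$, \emph{page} $i$ consists of
\begin{itemize}
\item a discrete subgroup $\Lambda_i\subset\R^N$, spanning a subspace $V_i$ of dimension $d_i\ge1$;
\item a symmetric probability measure $\mu_i$ on $\Lambda_i$, whose support is finite, contains $0$ and generates $\Lambda_i$;
\item a vertex weight $m_i>0$.
\end{itemize}
The edge weights are $m_i\mu_i(y-x)$. For the lazy SRW on $\Z^d$ we take $m_i=4d$. The pages in $I_d=\{i:d_i=d\}$ form \emph{level} $d$.

For distinct $i,j\in I$, fix a possibly empty \emph{spine} $\Sigma_{ij}=\Sigma_{ji}\subset\Lambda_i\cap\Lambda_j$. Let $\Gamma^+$ be the disjoint union of the pages, with the copies of $x$ in pages $i$ and $j$ identified whenever $x\in\Sigma_{ij}$. As in \cite{book}, the weights of identified vertices and edges are added, and $\pi$ denotes the resulting vertex weight. We also fix possibly empty killing sets $\Sigma_{i0}\subset\Lambda_i$, which we count among the spines. The graph $\Gamma$ is $\Gamma^+$ with the killed vertices deleted.

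A function on $\Gamma$ is thus a family $u=(u_i)_{i\in I}$ with $u_i=u_j$ on $\Sigma_{ij}$. Here and throughout, a component with index $0$ is identically zero. Set
\[\|u\|^2=\sum_im_i\sum_{x\in\Lambda_i}u_i(x)^2,\qquad
\cE(u)=\frac12\sum_im_i\sum_{x,v\in\Lambda_i}\mu_i(v)\big(u_i(x+v)-u_i(x)\big)^2 .\]
The kernel $\cK$ is the symmetric operator on $\ell^2(\Gamma,\pi)$ with $\ip{(1-\cK)u}{u}=\cE(u)$. In words, the walk picks a page through its current vertex with probability proportional to $m_i$ and takes a $\mu_i$-step. The \emph{heat kernel} is $p(n,x,y)=\cK^n(x,y)/\pi(y)$. A function $H$ is \emph{harmonic} if $\cK H=H$.

\subsection{Key hypotheses}

A subset of $\R^N$ is \emph{semialgebraic} if it is a finite union of sets defined by finitely many polynomial equations and inequalities. We assume the following.

\begin{enumerate}
\item[(G1)] For each $d$ there is a scalar product on $\R^N$ such that $\sum_v\mu_i(v)(v\cdot\xi)^2=2|\xi|^2$ for all $i\in I_d$ and $\xi\in V_i$.
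\item[(G2)] Each nonempty $\Sigma_{ij}$ is at finite Hausdorff distance from a closed semialgebraic set $S_{ij}\subset V_i\cap V_j$, where $V_0=\R^N$.
\item[(G3)] $\Gamma$ is connected and has at least one chamber (Definition \ref{chamber}).
\end{enumerate}

Hypothesis (G1) holds if the dimensions $d_i$ are distinct. It also holds if all pages are coordinate lattices with the lazy SRW. When there is no killing, a chamber always exists. On level $d$, lengths, gradients and integrals refer to the scalar product in (G1).

\subsection{The cone at infinity}

Let $S_{ij}^\infty$ be the set of limits of $\varepsilon_kx_k$ with $x_k\in S_{ij}$ and $\varepsilon_k\downarrow0$. It is a closed semialgebraic cone, empty if $\Sigma_{ij}$ is. Fix a partition of $\R^N$ into $\{0\}$ and finitely many connected smooth semialgebraic cones, all called \emph{strata}. We require each $V_i$, each $S_{ij}^\infty$ and the closure of each stratum to be a union of strata \cite[Chapter 9]{BCR}.

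Given a level $d$ and a stratum $X$, let $\sim_X$ be the equivalence relation on $I\cup\{0\}$ generated by
\[i\sim_Xj\ \text{ if }X\subset S_{ij}^\infty,\qquad\quad j\sim_X0\ \text{ if }d_j>d.\]
For distinct $i,j\in I_d\cup\{0\}$, the \emph{wall} $W_{ij}$ is the union of the closures of the strata $X$ with $\dim X\ge d-1$ and $i\sim_Xj$.

Put $w_i=m_i/\mathrm{covol}(\Lambda_i)$ and $\cH=\bigoplus_{i\in I}L^2(V_i,w_i\,dx)$. Let $\cF_d$ be the space of $f\in\bigoplus_{i\in I_d}H^1(V_i)$ such that $f_i=f_j$ on every stratum of dimension at least $d-1$ in $W_{ij}$. In dimension $d-1$ this is meant in the sense of traces. On $\bigoplus_d\cF_d$ consider the Dirichlet form
\[E(f)=\sum_iw_i\int_{V_i}|\nabla f_i|^2.\]
The closure $\cH_\infty\subset\cH$ of its domain is defined by the constraints on the strata of full dimension alone. The orthogonal projection $\Pi$ onto $\cH_\infty$ acts pointwise. It replaces $f_i(x)$ by its weighted mean over the class of $i$, or by zero on the class of $0$. Let $A\ge0$ be the operator of $E$ in $\cH_\infty$. Set $P_t=e^{-tA}\Pi$ and $R=(1+A)^{-1}\Pi$.

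\begin{definition}[Chambers]\label{chamber}
For each $i\in I_d$, remove from $V_i$ the wall $W_{i0}$ and all strata of dimension at most $d-2$. Glue the remaining open sets to each other along the walls $W_{ij}$. The finitely many connected components of the result are the \emph{chambers} of level $d$.
\end{definition}

\begin{lemma}\label{cone}
We have $\cH_\infty=\bigoplus_\cC L^2(\cC)$, and $P_t$ preserves each summand and is positivity improving on it. Each chamber $\cC$ of level $d$ carries a function $h_\cC>0$, homogeneous of some degree $\gamma_\cC\ge0$ and bounded on the unit sphere, such that
\[\Phi_{\cC,t}=t^{-\alpha_\cC}h_\cC\,e^{-|x|^2/4t},\qquad\text{where }\alpha_\cC=\frac d2+\gamma_\cC,\]
satisfies $P_s\Phi_{\cC,t}=\Phi_{\cC,t+s}$.
\end{lemma}

\begin{proof}
Almost every line in $V_i$ misses the strata of dimension at most $d-2$, and $f_i$ vanishes on $W_{i0}$. Hence $f\in\cF_d$ implies $f1_\cC\in\cF_d$, which gives the splitting. The indicator of an invariant subset of $\cC$ is locally in $H^1$ and respects the constraints, so it is constant. Thus $P_t$ is irreducible on $\cC$. Being symmetric, it is positivity improving.

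Let $d\ge2$. The same constraints define a Dirichlet form on the intersection of $\cC$ with the unit sphere. This form is irreducible and satisfies the Sobolev inequality of the sphere. So its least eigenvalue $\lambda_\cC$ has a bounded positive eigenfunction $\phi$. Define $\gamma_\cC\ge0$ and $h_\cC$ by
\begin{equation}\label{gamma}
\gamma_\cC(\gamma_\cC+d-2)=\lambda_\cC,\qquad h_\cC(x)=|x|^{\gamma_\cC}\phi(x/|x|).
\end{equation}
Separation of variables gives $A\Phi_{\cC,t}=-\partial_t\Phi_{\cC,t}$, since functions vanishing near the origin are dense in $\cF_d$. If $d=1$, take $h_\cC=1$ when $\cC$ contains the origin. Otherwise $\cC$ is a half-line with a Dirichlet condition, and we take $h_\cC=|x|$.
\end{proof}

We extend $h_\cC$ by zero, write $\Phi_\cC=\Phi_{\cC,1}$, and normalize so that $\ip{h_\cC}{\Phi_\cC}=1$.

\subsection{Rescaling}

Fix a fundamental parallelepiped of each $\Lambda_i$, and let $\lfloor x\rfloor$ be the lattice point whose cell contains $x\in V_i$. The formulas
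\[(J_ru)_i(x)=r^{d_i/2}u_i(\lfloor rx\rfloor),\qquad(U_sf)_i(x)=s^{d_i/2}f_i(sx)\]
define an isometry $J_r:\ell^2(\Gamma)\to\cH$ and a unitary operator $U_s$ on $\cH$, with $J_{sr}=U_sJ_r$. Set
\[R_r=J_r\big(1+r^2(1-\cK)\big)^{-1}J_r^*,\qquad P_t^r=J_re^{-tr^2(1-\cK)}J_r^*.\]
Let $\langle x\rangle=(1+x_1^2+\dots+x_N^2)^{1/2}$ and $\|f\|_\kappa=\|e^{\kappa(x_1^2+\dots+x_N^2)^{1/2}}f\|$.

\begin{lemma}\label{weights}
There is $\kappa_0>0$ such that the following hold for $|\kappa|\le\kappa_0$.
\begin{enumerate}[(a)]
\item The operators $R$, $R_r$, $P_t$, $P_t^r$ and $J_r\cK^mJ_r^*$ are bounded for $\|\cdot\|_\kappa$, uniformly in $r\ge1$, $t\le3$ and $m\le3r^2$.
\item If $|g|\le e^{\kappa\langle x\rangle}$, then $|Rg|\le2e^{\kappa\langle x\rangle}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Carne's bound \cite{Carne} states that $\|1_F\cK^m1_{F'}\|\le2e^{-D^2/2m}$ for sets $F,F'$ at graph distance $D$. Summing over shells of width $r$ bounds the weighted norm of $J_r\cK^mJ_r^*$ by $C(1+m/r^2)e^{C\kappa^2m/r^2}$. The Davies--Gaffney estimate gives the bound $e^{C\kappa^2t}$ for $P_t$. Averaging over time proves (a).

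For (b), the function $\psi=e^{\kappa\langle x\rangle}$ satisfies $(1-\Delta)\psi\ge\psi/2$ on every page. Test the equation for $Rg$ against $(\pm Rg-2\psi)_+$, first for compactly supported $g$.
\end{proof}

Since $t^{\alpha_\cC}\Phi_{\cC,t}\to h_\cC$ as $t\to\infty$, it follows that $P_sh_\cC=Rh_\cC=h_\cC$.

\section{Geometry of the spines}\label{geometry}

In this section and the next, the level $d$ is fixed. Pages of dimension less than $d$ are \emph{lower}, and pages of dimension greater than $d$ are \emph{higher}. The strata of dimension $d-2$ are the \emph{seams}. Let $\cY$ be their union and $\cW$ the union of all strata of dimension at most $d-1$.

\subsection{Semialgebraic sets}

We use the following standard facts. See \cite{BCR,vdD} for (S1)--(S3), \cite{YC} for (S4) and \cite{Kur} for (S5).
\begin{enumerate}
\item[(S1)] A semialgebraic function of $t$ is, as $t\to\infty$, zero or asymptotic to a multiple of a rational power of $t$. Only finitely many powers occur in a semialgebraic family.
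\item[(S2)] (\L ojasiewicz) Let $Z\subset F$ be compact and semialgebraic. A semialgebraic function on $F\setminus Z$ that is locally bounded below by positive constants is at least $\varrho_Z^q$ for some $q$, where $\varrho_Z=\min\{\frac12,\dist(\cdot,Z)\}$. For compact semialgebraic sets $F_k$ with a common point, $\dist(x,\bigcap F_k)\le C(\sum\dist(x,F_k))^c$ on bounded sets.
\item[(S3)] The connected components of the members of a semialgebraic family form finitely many semialgebraic families, and a point can be chosen semialgebraically in each. Semialgebraic sets and maps are $C^2$ off nowhere dense semialgebraic subsets.
\item[(S4)] Uniformly in a semialgebraic family, the part of a set of dimension $k$ in a ball of radius $\rho$ is covered by $C(\rho/s)^k$ balls of radius $s\le\rho$.
\item[(S5)] Up to a set of smaller dimension, a bounded semialgebraic set of dimension $k$ is a finite union of graphs of Lipschitz semialgebraic maps over open subsets of $k$-dimensional subspaces.
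\end{enumerate}

For $x\in S_{ij}$ we have $\dist(x,S_{ij}^\infty)=o(|x|)$ by compactness. For $x\in S_{ij}^\infty$ we have $\dist(x,S_{ij})=o(|x|)$, because $\dist(t\theta,S_{ij})/t$ is $1$-Lipschitz in $\theta$ and has a limit by (S1). Applying (S1) again,
\begin{equation}\label{rate}
\dist(x,S_{ij})+\dist(x,S_{ij}^\infty)\le C(1+|x|)^{1-c}\qquad(x\in S_{ij}\cup S_{ij}^\infty).
\end{equation}

Two pages can also communicate through lower pages. For distinct $i\in I_d$ and $j\in I_d\cup\{0\}$, a \emph{chain} from $i$ to $j$ is a sequence of distinct indices $i=k_0,\dots,k_m=j$ in which $k_1,\dots,k_{m-1}$ are lower pages. If $j=0$, we also allow $k_m$ to be any higher page. Set
\[D_{ij}(x)=\min_{\text{chains}}\ \sum_{s=1}^m\dist(x,S_{k_{s-1}k_s}),\qquad S_{ij}^M=\{x\in\R^N:D_{ij}(x)\le M\}.\]
The cones of a chain intersect in a union of strata $X$ with $i\sim_Xj$. So by \eqref{rate} and (S2),
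\begin{equation}\label{near}
\text{if $M\le\sqrt T$, each $x\in S_{ij}^M\cap B(0,T)$ is within $CT^{1-c}$ of such a stratum.}
\end{equation}

\subsection{Walls}

Walls may have cusps, but they are uniformly thick away from a set of codimension three. Sets of negative dimension are empty.

\begin{lemma}\label{fat}
There are $q$ and a compact semialgebraic set $Z$ of dimension at most $d-3$ with the following property. Let $X\subset W_{ij}$ be a stratum of dimension at least $d-1$, let $x\in\overline X$ with $|x|\le1$, and let $\rho\le\varrho_Z(x)^q$. Then $\overline X\cap B(x,\rho)$ contains the graph of a $C$-Lipschitz map over a $(d-1)$-dimensional ball of radius $c\rho$.
\end{lemma}

\begin{proof}
The case $d=1$ is trivial. Suppose $\dim X=d-1$. By (S5), the closure of $X\cap B(0,2)$ is a finite union of Lipschitz graphs over closures of open sets $O\subset\R^{d-1}$. Off a closed set $O'$ of dimension at most $d-3$, the boundary of $O$ is a $C^2$ hypersurface with $O$ on at least one side. For $x'\in\overline O$, consider the largest $\rho\le1$ such that $O\cap B(x',s)$ contains a ball of radius $s/10$ for all $s<\rho$. It is locally bounded below off $O'$. Apply (S2), and let $Z$ be the union of the graphs over the sets $O'$.

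If $\dim X=d$, then $X$ is open in a page. Either $\overline X$ contains the ball of radius $\rho/2$ about $x$ in that page, or this ball meets the closure of a $(d-1)$-dimensional stratum in $\overline X$. In the second case, apply the first part.
\end{proof}

\subsection{Seams and their networks}

Let $d\ge2$ and let $Y$ be a seam. Let $Y^1$ be its intersection with the unit sphere if $d\ge3$, and $Y^1=Y=\{0\}$ if $d=2$.

\begin{lemma}\label{generic}
Let $\varphi(\theta,M,t)$ be a positive semialgebraic function on $Y^1\times[2,\infty)^2$. There are $q$, a compact semialgebraic set $Z^1\supset\overline{Y^1}\setminus Y^1$ with $\dim Z^1<\dim Y^1$, and a locally constant function $a$ on $Y^1\setminus Z^1$ with finitely many values, such that
\begin{equation}\label{region}
M^{-q}t^{a(\theta)}\le\varphi(\theta,M,t)\le M^qt^{a(\theta)}\qquad\text{whenever }M\ge\varrho_{Z^1}(\theta)^{-q},\ t\ge M^q.
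\end{equation}
\end{lemma}

\begin{proof}
By (S1), $\varphi$ is within a factor $2$ of $b(\theta,M)t^{a(\theta,M)}$ for $t\ge t_0(\theta,M)$. Here $a,b,t_0$ are semialgebraic and $a$ takes finitely many values. Apply (S1) in the variable $M$. There are $q$ and a semialgebraic function $M_0(\theta)$ such that, for $M\ge M_0(\theta)$, the exponent $a$ does not depend on $M$ and $2b,2/b,t_0\le M^q$. Off a suitable set $Z^1$, the functions $a$ and $M_0$ are continuous. Now apply (S2) to $1/M_0$.
\end{proof}

We call the parameters in \eqref{region} \emph{generic}. We use the lemma for finitely many functions, enlarging $q$ and $Z^1$ each time. Taking $\varphi=1+t1_F$ shows that membership of generic parameters in a semialgebraic set $F$ is independent of $M,t$ and locally constant in $\theta$. In particular, generic parameters avoid a given nowhere dense semialgebraic set.

Consider the slice $\{t\theta+z:z\perp T_\theta Y,\ |z|\le t\}$. We call the connected components $K$ of its intersection with $S_{ij}^M$ the \emph{$ij$-pieces}. Using (S3), mark one point in each piece, and also mark $t\theta$. For marked points $\zeta,\zeta'$, apply Lemma \ref{generic} to
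\begin{equation}\label{lengths}
1+|\zeta-\zeta'|,\qquad1+\dist(\zeta,V_i),\qquad1+\dist(\zeta,K),\qquad1+\diam K.
\end{equation}
Their exponents lie in $[0,1]$. We call them \emph{heights} and write them as $\hgt(\zeta,\zeta')$, $\hgt(\zeta,V_i)$, $\hgt(\zeta,K)$ and $\hgt K$. They do not depend on $M$. From now on we keep only the marked points with $\hgt(\zeta,t\theta)<1$. Let $0=a_0<\dots<a_m=1$ list $0$, $1$ and all heights that occur.

\begin{definition}[Network of a seam]\label{network}
The nodes are the triples $(i,\zeta,a_k)$ with $i\in I_d$ and $a_k\ge\hgt(\zeta,V_i)$. We regard $(i,\zeta,a_k)$ and $(i,\zeta',a_k)$ as the same node if $\hgt(\zeta,\zeta')\le a_k$. Join $(i,\zeta,a_k)$ to $(i,\zeta,a_{k+1})$ by a single edge of conductance
\[\frac{2\pi w_i}{a_{k+1}-a_k}.\]
This gives one tree for each page, with its root at height $1$. Now short $(i,\zeta,a_k)$ to $(j,\zeta,a_k)$, or to the ground if $j=0$, whenever $a_k<1$ and some $ij$-piece $K$ satisfies
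\[\hgt(\zeta,K)\le a_k\le\hgt K.\]
For $y$ on the ray through $\theta$ and $\xi\in\R^{I_d}$, let $b_y(\xi)$ be the least energy of a potential that vanishes on the ground and has the values $\xi_i$ at the roots.
\end{definition}

These trees are close in spirit to the trees of Puiseux roots of Kuo and Lu \cite{KL}. The minimizing potential is linear in $\xi$. The quadratic form $b_y$ involves only the pages containing $Y$, and only finitely many such forms occur. For $f,f'$ of level $d$, define
\begin{equation}\label{Bform}
B(f,f')=\int_\cY b_y\big(f(y),f'(y)\big)\,dy,\qquad B(f)=B(f,f).
\end{equation}
Here $dy$ is $(d-2)$-dimensional Hausdorff measure, and $f_i(y)$ is the limit of the means of $f_i$ over small balls about $y$. Lemma \ref{decay} shows that these limits exist where we need them. We set $B=0$ if $d=1$, and $B(f,f')=0$ if $f,f'$ have different levels.

\begin{lemma}\label{seam}
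The following hold for generic parameters.
\begin{enumerate}[(a)]
\item If an $ij$-piece $K$ has $\hgt(t\theta,K)<1$ and $\hgt K=1$, then $\theta\in W_{ij}$.
\item Let $d\ge3$ and fix $M$. For each marked point, $\zeta-t\theta$ is a $C^1$ function of $t\theta\in Y$, with derivative at most $M^qt^{-c}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $\theta,M$ and let $t\to\infty$. The connected sets $K/t$ approach $\theta$, and their diameters are bounded below. By \eqref{near}, for each small $s>0$ there is a point $x$ with $|x-\theta|=s$ and $x-\theta\perp T_\theta Y$ that lies in a stratum $X$ with $i\sim_Xj$. For small $s$ we have $X\ne Y$ and $\theta\in\overline X$, so $\dim X\ge d-1$.

(b) The map $z=\zeta-t\theta$ is $C^1$ for generic parameters by (S3). Apply Lemma \ref{generic} to $|Dz|+1/t$, and suppose the exponent is nonnegative near some $\theta$. Fix a large $M$ and a small semialgebraic coordinate cube about $\theta$ in $Y$. As $T\to\infty$, the maps $y\mapsto z(Ty)/T$ tend to zero uniformly on the cube, while their derivatives stay bounded below. But their components have boundedly many intervals of monotonicity on each coordinate segment. So the derivatives tend to zero in $L^1$, a contradiction.
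\end{proof}

We add to $Z$ the strata of dimension at most $d-3$ and the cones over the sets $Z^1$, all intersected with the closed unit ball. We still have $\dim Z\le d-3$.

\section{Gluing resolvents}\label{gluing}

Write $L=\log r$ and $\ell=\log L$. This section proves the following expansion.

\begin{theorem}\label{resolvent}
There is $\eta>0$ such that the following holds for all large $r$. If $g\in\cH_\infty$ has level $d$, satisfies $|g|\le1$ and is supported in $B(0,\ell^2)$, then
\[\Big|\ip{g}{(R-R_r)g}-\frac{B(Rg)}{L}\Big|+\|(R-R_r)g\|^2\le L^{-1-\eta}.\]
\end{theorem}

We compare two variational problems. For a function $u$ on $\Gamma$, put $u^\flat=r^{-d/2}J_ru$ and
\[\cN(u)=r^{2-d}\cE(u)+r^{-d}\|u\|^2,\qquad\cJ_r(u)=\cN(u)-2\ip{g}{u^\flat}.\]
The minimum of $\cJ_r$ is $-\ip g{R_rg}$. The minimizer $u$ satisfies $u^\flat=R_rg$ and $\cN(u)\le\|g\|^2\le\ell^C$. By the maximum principle, $|u|\le1$. For $v\in\bigoplus_{I_d}H^1(V_i)$, put
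\[E_1(v)=E(v)+\|v\|^2,\qquad\cJ(v)=E_1(v)-2\ip gv.\]
The minimum of $\cJ$ on $\cF_d$ is $-\ip g{Rg}$, attained at $f=Rg$. We have $|f|\le1$, and Lemma \ref{weights} gives $|f|\le e^{C\ell^2-c|x|}$.

\subsection{Scales and basic inequalities}

A quantity is \emph{negligible} if it is $O(L^{-k})$ for every $k$, uniformly in $g$. We use three negligible scales,
\[\sigma=e^{-\ell^2},\qquad\tau=e^{-\ell^3},\qquad\delta=e^{-\ell^4}.\]
For large $r$, each is smaller than any fixed power of the one before, and $r^{-c}$ is smaller than any fixed power of $\delta$. Let $Z_r=10\ell^3Z$ and
\[\Omega_k=\{x\in\R^N:|x|\le k\ell^3,\ \dist(x,Z_r)\ge\sigma/k\},\qquad1\le k\le5.\]
Take a cutoff $\chi$ equal to $1$ on $\Omega_1$ and supported in $\Omega_2$, with gradient at most $C/\sigma$ on $[Z_r]_\sigma$ and at most $C$ elsewhere. By (S4), the set $[Z_r]_{2\sigma}$ meets each $V_i$, $i\in I_d$, in volume at most $\ell^C\sigma^3$. The bounds on $f$ and Caccioppoli's inequality therefore give
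\begin{equation}\label{cutoff}
\|\nabla\chi\|\le\ell^C,\qquad\int_{\chi\ne1}\big(|\nabla f|^2+f^2+g^2\big)+E_1(f-\chi f)\ \text{ is negligible.}
\end{equation}
Integrals with no page specified are sums over the pages of level $d$.

By (S2), the radii of curvature and of normal injectivity of $\cY$ are at least $\sigma^C$ on $\Omega_5$. So is the distance from a point of a seam in $\Omega_5$ to any page not containing that seam. Hence each $x\in[\cY]_\tau\cap\Omega_4$ can be written uniquely as $x=y+z$ with $y\in\cY$, $z\perp T_y\cY$ and $|z|\le\tau$. The derivatives of $x\mapsto y$ and $x\mapsto z$ differ negligibly from orthogonal projections. On a page containing the seam, $dx$ and $dy\,dz$ agree up to a negligible relative error.

\begin{lemma}[Trace inequalities]\label{trace}
Let $\nu$ be a measure, and let $\bar v$ denote the mean of $v$.
\begin{enumerate}[(a)]
\item On $\Lambda_j$, if $\nu(B(x,s))\le s^k$ for $s\ge1$ and $k\le d_j-2$, then $\int u_j^2\,d\nu\le CL(\cE(u)+r^{-2}\|u\|^2)$. If $k\le d_j-3$, the factor $L$ can be omitted.
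\item On $\R^d$, if $\nu(B(x,s))\le s^{d-2}\min\{1,s^2/\delta^2\}$, then $\int v^2d\nu\le C\ell^4\|v\|_{H^1}^2$.
\item On a planar disc of radius $\rho$, if $\nu$ has mass one and $\nu(B(x,s))\le\delta^{-3}s/\rho$, then $|\int v\,d\nu-\bar v|^2\le C\ell^4\int|\nabla v|^2$.
\item On a $d$-dimensional ball of radius $\rho$, if $\nu$ has mass one and $\nu(B(x,s))\le C(s/\rho)^{d-1}$, then $|\int v\,d\nu-\bar v|\le C\rho^{1-d}\int|\nabla v|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Schur's test, the best constant in (a) or (b) is at most $\sup_x\int G(x,\cdot)\,d\nu$, where $G$ is the corresponding resolvent kernel on $\Lambda_j$ or $\R^d$. The standard heat kernel bounds on these spaces bound this by a multiple of
\[\int_0^\infty e^{-t/r^2}(1+t)^{(k-d_j)/2}\,dt\qquad\text{or}\qquad\int_0^\infty\frac{e^{-t}\,dt}{t+\delta^2}.\]
For (c), scale to $\rho=1$, extend $v-\bar v$ to the plane and argue in the same way. The integrand is now $e^{-t}t^{-1}\min\{1,\delta^{-3}\sqrt t\}$. Part (d) is the $W^{1,1}$ trace inequality \cite[Section 1.4]{Maz} combined with Poincar\'e's inequality.
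\end{proof}

We interpolate lattice functions in a way that does not increase energy. For $i\in I_d$, let $\varphi_i$ be the convolution of the indicator of the fundamental cell with the uniform probability measures on the segments $[0,v]$, $v\in\operatorname{supp}\mu_i\setminus\{0\}$. Set
\[\tilde u_i(x)=\sum_{z\in\Lambda_i}u_i(z)\varphi_i(rx-z).\]
Then $\tilde u_i(x)$ is a convex combination of nearby values of $u_i$. Likewise $r^{-1}v\cdot\nabla\tilde u_i(x)$ is a convex combination of nearby increments $u_i(z)-u_i(z-v)$. By Jensen's inequality and (G1), the \emph{defect}
\[\mathcal D(u)=\cN(u)-E_1(\tilde u)\]
is nonnegative. Since Jensen's inequality holds pointwise, we get two further bounds.
\begin{enumerate}
\item[(D1)] The pages outside level $d$ contribute at most $\mathcal D(u)$ to $\cN(u)$.
\item[(D2)] For any $F\subset\R^N$, the edges of level $d$ in $rF$ contribute at most $\mathcal D(u)+\int_{[F]_{C/r}}|\nabla\tilde u|^2$ to $\cN(u)$.
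\end{enumerate}
On level $d$ we also have $\|\tilde u-u^\flat\|^2\le Cr^{-2}\cN(u)$.

\subsection{Estimates near the walls}

Given a ball $Q\subset\R^N$, consider the equivalence relation on $I_d\cup\{0\}$ generated by the pairs with $W_{ij}\cap2Q\ne\emptyset$. For $v=(v_i)$ and a page $i$ meeting $2Q$, define a constant $c_{Q,i}(v)$ as follows. It is $0$ if $i$ is in the class of $0$. Otherwise it is the mean of $v_j$ over $4Q\cap V_j$, where $j$ is a fixed representative of the class of $i$. The family $c_Q(v)$ satisfies all the constraints of $\cF_d$ inside $2Q$.

\begin{lemma}\label{poincare}
There are $s_0<2$ and $C_0$ such that, for each ball $Q$ of radius $\rho\le\sigma^{C_0}$ meeting $\Omega_5$,
\begin{equation}\label{P1}
\rho^{-d-2}\int_{2Q}|v-c_Q(v)|^2\le C\Big(\rho^{-d}\int_{4Q}|\nabla v|^{s_0}\Big)^{2/s_0}\qquad(v\in\cF_d).
\end{equation}
If $\rho=\tau$, then for every $u\in\ell^2(\Gamma)$,
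\begin{equation}\label{P2}
\int_{2Q}|\tilde u-c_Q(\tilde u)|^2\le C\tau^2\int_{4Q}|\nabla\tilde u|^2+r^{-1/2}\cN(u).
\end{equation}
\end{lemma}

\begin{proof}
By the Sobolev--Poincar\'e inequality in each page, it suffices to compare the means in pages $i$ and $j$ when $W_{ij}$ meets $2Q$. Lemma \ref{fat} gives a Lipschitz graph $G\subset3Q$ over a $(d-1)$-dimensional ball $G'$ of radius $c\rho$. It lies in the closure of a stratum $X$ with $i\sim_Xj$. Lemma \ref{trace}(d), applied to normalized surface measure on $G$, proves \eqref{P1}.

For \eqref{P2}, cut a sequence of links realizing $i\sim_Xj$ at the indices that are not lower pages. This reduces us to a single chain from $i$ to $j$ whose cones all contain $X$. Let $S$ be the intersection of the sets $S_{k_{s-1}k_s}$ of this chain. We claim that the projection of $r^{-1}S\cap4Q$ covers half of $G'$.

If the chain has one link, this projection is $r^{-c}$-dense in $G'$ by \eqref{rate}. The uncovered part of $G'$ is then within $r^{-c}$ of the boundary of the projection. That boundary has dimension at most $d-2$, and (S4) proves the claim. If the chain has several links, its lower pages all span the same $(d-1)$-dimensional space, which contains $X$ and all the sets $S_{k_{s-1}k_s}$. The same argument in that space shows that each $r^{-1}S_{k_{s-1}k_s}$ covers all but a fraction $o(1)$ of $G$. The claim follows again.

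Choosing a point above each covered point of $G'$, we obtain a probability measure $\nu$ on $r^{-1}S\cap4Q$ with $\nu(B(x,s))\le C(s/\tau)^{d-1}$. Near each point of $S$, the two ends of the chain are joined by a path of bounded length in $\Gamma^+$. Hence
\[\int|\tilde u_i-\tilde u_j|^2\,d\nu\le C(\tau r)^{1-d}L\big(\cE(u)+r^{-2}\|u\|^2\big)=C\tau^{1-d}\frac Lr\,\cN(u).\]
If the chain ends in a higher page, we have used Lemma \ref{trace}(a) there with $k=d-1$. Lemma \ref{trace}(d) now gives \eqref{P2}.
\end{proof}

\begin{lemma}\label{decay}
For $0<s\le C\tau$, the function $f=Rg$ satisfies
\begin{equation}\label{edecay}
\int_{[\cW]_s\cap\Omega_4}|\nabla f|^2\le\sigma^{-C}s^c.
\end{equation}
The values $f(y)$ in \eqref{Bform} exist for almost every $y\in\cY$. In $L^2(\cY\cap\Omega_3)$, they are within $\sigma^{-C}s^c$ of the means of $f$ over the balls of radius $s$ about $y$. The same holds for the means over the normal discs of radius $s$.
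\end{lemma}

\begin{proof}
Let $Q$ be as in Lemma \ref{poincare} and let $\psi$ be a cutoff between $Q$ and $2Q$. Test the equation for $f$ against $\psi^2(f-c_Q(f))\in\cF_d$. Using $|g-f|\le2$ and \eqref{P1}, we find that $G=1+|\nabla f|$ satisfies
\[\Big(\rho^{-d}\int_QG^2\Big)^{1/2}\le C\Big(\rho^{-d}\int_{4Q}G^{s_0}\Big)^{1/s_0}.\]
Now $\bigcup_{I_d}V_i$, with $d$-dimensional measure, is a doubling metric measure space. Gehring's lemma in such spaces \cite[Theorem 3.3]{ZG} says that, if this inequality holds for all balls in a ball $Q_0$, then for some $c>0$ the $L^{2+c}$ mean of $G$ on $cQ_0$ is at most $C$ times its $L^2$ mean on $Q_0$. Thus $\int_{\Omega_4}G^{2+c}\le\sigma^{-C}$. H\"older's inequality and (S4) give \eqref{edecay}.

Compare the mean over a ball of radius $s$ with the mean over the ball of radius $2s$, or over the normal disc of radius $s$. By Poincar\'e's inequality, the squared $L^2(\cY\cap\Omega_3)$ norm of the difference is at most $C\int_{[\cY]_{Cs}\cap\Omega_4}|\nabla f|^2$. Sum over dyadic $s$. Existence almost everywhere on all of $\cY$ follows by letting $r\to\infty$ with $g$ fixed.
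\end{proof}

In particular $B(f)\le\ell^C$. By Lemma \ref{weights}(b), the values on $\cY$ also exist for $Rg$ whenever $g$ has polynomial growth. This covers $h_\cC$ and $\Phi_{\cC,t}$.

Finally, fix a partition of unity $(\psi_Q)$ on $\R^N$, subordinate to balls $Q$ of radius $\tau$ with bounded overlap, with $|\nabla\psi_Q|\le C/\tau$. Write $\sum'$ for the sum over the balls with $2Q\cap\cW\ne\emptyset$. Then $\omega=\sum'\psi_Q$ equals $1$ on $[\cW]_\tau$ and vanishes off $[\cW]_{3\tau}$.

\subsection{The upper bound}

\begin{lemma}\label{upper}
There is a function $\hat u$ on $\Gamma$ such that $\|\hat u^\flat-f\|$ is negligible and
\[\cJ_r(\hat u)\le\cJ(f)+\frac{B(f)}L+\frac{\ell^C}{L^2}.\]
\end{lemma}

\begin{proof}
Take $M=1/\tau$. We first construct functions $F_i$ on $[V_i]_{M/r}$, $i\in I_d$, such that
\begin{equation}\label{match}
F_i(x)=F_j(x)\qquad\text{whenever }rx\in S_{ij}^M.
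\end{equation}
The energy estimates for $F_i$ will hold on every translate of $V_i$ by a vector of length at most $C/r$. Let $\pr_i$ be the orthogonal projection onto $V_i$.

\smallskip\noindent\emph{Step 1: walls.} On $[V_i]_{\tau/4}\cap\Omega_3$, set
\[f_i^\tau=\sum\nolimits'\psi_Q\,c_{Q,i}(f)+(1-\omega)\,f_i\circ\pr_i.\]
Off $\cW$ we have $|\Delta f_i|\le2$, so interior estimates give $|\nabla f_i^\tau|\le C/\tau$. By \eqref{P1} and \eqref{edecay}, the $H^1$ norm of $f_i^\tau-f_i\circ\pr_i$ is negligible. Moreover
\begin{equation}\label{wallmatch}
f_i^\tau=f_j^\tau\quad\text{on }[W_{ij}]_{\tau/4}\cap\Omega_3.
\end{equation}
Indeed, the constants $c_Q$ involved agree. Where $\omega\ne1$, the point projects into a $d$-dimensional stratum of $W_{ij}$, on which $f_i=f_j$.

Let $\Xi$ be the map that sends $x=y+z$ to $y$ for $|z|\le\delta$, is the identity for $|z|\ge2\delta$, and interpolates radially in between. Outside the tube $[\cY]_\delta$, set $F_i=\chi\cdot f_i^\tau\circ\Xi$. Composing with $\Xi$ changes $f_i^\tau$ by at most $\ell^C\delta/\tau$ in $H^1$. So by \eqref{cutoff}, outside the tube $F_i$ differs negligibly from $f_i\circ\pr_i$ in $H^1$. By \eqref{near}, a point of $r^{-1}S_{ij}^M\cap\Omega_2$ outside the tube is within $r^{-c}$ of $W_{ij}$. Hence \eqref{match} holds outside the tube.

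\smallskip\noindent\emph{Step 2: seams.} For $y\in\cY\cap\Omega_3$ write $ry=t\theta$, with $t=r$ if $d=2$. The parameters $(\theta,M,t)$ are generic, and
\begin{equation}\label{fuzz}
\text{a length in \eqref{lengths} of height $a$ lies between $\delta^{1/2}r^a$ and $\delta^{-1/2}r^a$.}
\end{equation}
Take the minimizing potential of the network with root values $\xi_i=f_i^\tau(y)$. Extend it affinely along the edges, and write it as $w(i,\zeta,a)$. Define a continuous function $\mathfrak a:[0,\infty)\to[0,1]$ as follows. It equals $a_k$ on $[\delta^2r^{a_k},\delta^{-2}r^{a_k}]$, is affine in $\log s$ between these intervals, and is constant before the first and after the last. For $x=y+z$ in the tube, set
\[F_i(x)=\chi(x)\,w\big(i,\zeta,\mathfrak a(|rx-\zeta|)\big),\qquad\zeta\text{ a marked point nearest to }rx.\]
Write $a=\mathfrak a(|rx-\zeta|)$. By \eqref{fuzz} we have $a\ge\hgt(\zeta,V_i)$ on $[V_i]_{M/r}$. We also have $a\ge\hgt(\zeta,\zeta')$ if $\zeta'$ is another nearest point, and $a=1$ on the boundary of the tube. So $F_i$ is well defined and continuous.

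To check \eqref{match} in the tube, let $rx$ lie in an $ij$-piece $K$. Then $\hgt(\zeta,K)\le a$ and $\hgt(\zeta,K)<1$. If $\hgt K<1$, the marked point of $K$ was kept, so $|rx-\zeta|\le\diam K$ and $a\le\hgt K$. The shorts in the network give $w(i,\zeta,a)=w(j,\zeta,a)$. If $\hgt K=1$, we also need $\xi_i=\xi_j$, and this follows from Lemma \ref{seam}(a) and \eqref{wallmatch}.

Next we compute the energy in the tube. Differentiating $\chi$ and $\xi$ gives terms of size $C/\tau$, whose contribution is negligible. By Lemma \ref{seam}(b), the gradient of $x\mapsto|x-\zeta/r|$ exceeds $1$ by at most a negligible amount. Consider an edge from $(i,\zeta,a_k)$ to $(i,\zeta,a_{k+1})$ with potential drop $\Delta w$. In each normal plane, $\mathfrak a$ traverses this edge within an annulus about $\zeta$ of logarithmic width $(a_{k+1}-a_k)L+O(\ell^4)$. In this region, the distances to the marked points representing the edge agree up to a factor $1+O(\delta)$. The energy in the plane is therefore at most
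\[\frac{2\pi w_i(\Delta w)^2}{(a_{k+1}-a_k)L}\Big(1+\frac{C\ell^4}L\Big).\]
Sum over the edges and integrate in $y$. By \eqref{P1} and Lemma \ref{decay}, $f^\tau-f$ is negligible in $L^2(\cY\cap\Omega_3)$. So the tube contributes at most $B(f)/L+\ell^C/L^2$.

\smallskip\noindent\emph{Step 3: sampling.} Let $s=\sum_{i\in I_d}s_i$, where the $s_i$ are independent and uniform in the fundamental cells. Put $\hat u_i(x)=F_i((x+s)/r)$. By Jensen's inequality and (G1), the mean over $s_i$ of the rescaled lattice energy of $\hat u_i$ is at most the energy of $F_i$ on a translate of $V_i$. So we can fix $s$ such that level $d$ contributes at most $E(f)+B(f)/L+\ell^C/L^2$ to $r^{2-d}\cE(\hat u)$. On level $d$, $\hat u^\flat-f$ is negligible in $L^2$.

Let $\mathcal Z$ be the set of marked points for all $y\in\cY\cap\Omega_3$. It lies in a member of a fixed semialgebraic family of sets of dimension at most $d-2$. By construction,
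\[|\nabla\hat u_i(x)|\le\epsilon(x):=\frac C{\tau r}+\frac C{\delta^{-2}+\dist(x,\mathcal Z)}.\]

\smallskip\noindent\emph{Step 4: the other pages.} Call a vertex of $\Gamma^+$ \emph{upper} if it is killed or lies in a page of dimension at least $d$. Set $\hat u=\hat u_i$ on page $i\in I_d$, and $\hat u=0$ on higher pages and killed vertices.

Consider a path of length at most $5L^2$ between upper vertices $x$ and $x'$. Cut the sequence of pages it uses at those that are not lower, and erase loops. The resulting chains have $D_{ij}(x+s)\le CL^2\le M$. By \eqref{match}, $\hat u$ is well defined on upper vertices, and
\begin{equation}\label{lip}
|\hat u(x)-\hat u(x')|\le CL^2\epsilon(x).
\end{equation}

For any other vertex $x$, let $x^*$ be a nearest upper vertex in $\Gamma^+$, at graph distance $n(x)$. Set $\hat u(x)=\psi(n(x)/L^2)\hat u(x^*)$, where $\psi$ is Lipschitz, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. By \eqref{lip}, the increments of $\hat u$ at a vertex $x$ of a lower page are at most
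\[CL^2\epsilon(x)+CL^{-2}1_{\{L^2/2\le n(x)\le3L^2\}},\]
and they vanish outside $B(0,3\ell^3r)$. By (S4), a lower page has at most $\ell^C\rho\,r^{d-2}$ vertices within distance $\rho$ of $\mathcal Z$, for $1\le\rho\le\ell^Cr$. Hence $r^{2-d}\sum L^4\epsilon(x)^2$ is negligible.

We claim that a lower page $k$ has at most $\ell^CL^2r^{d-2}$ vertices in $B(0,3\ell^3r)$ with $L^2/2\le n(x)\le3L^2$. This is clear if $d_k\le d-2$, so let $d_k=d-1$. Let $F\subset V_k$ be the union of the proper subspaces $V_k\cap V_j$ and the boundaries in $V_k$ of the sets $S_{ij}\cap V_k$. Its dimension is at most $d-2$. Suppose $n(x)\le3L^2$ and $\dist(x,F)>CL^2$, with $C$ large. Then every lower page on a shortest path from $x$ to $x^*$ spans $V_k$. The sets $S_{ij}$ crossed on the way lie in $V_k$, come near $x$ and have no boundary near $x$. So they all contain $x$, and $n(x)\le C$. The vertices in the claim therefore lie in $[F]_{CL^2}$, and (S4) proves the claim.

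Thus the lower pages contribute at most $\ell^C/L^2$ to $r^{2-d}\cE(\hat u)$, and at most $\ell^C/r$ to $\|\hat u^\flat\|^2$.
\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lower}
For some $\eta>0$, the minimizer $u$ of $\cJ_r$ satisfies
\[\cJ_r(u)\ge\cJ(f)+\frac{B(f)}L-L^{-1-\eta}.\]
\end{lemma}

\begin{proof}
\emph{Step 1: $\tilde u$ is almost a test function.} The function
\[v=\chi\Big(\sum\nolimits'\psi_Q\,c_Q(\tilde u)+(1-\omega)\Pi\tilde u\Big)\]
belongs to $\cF_d$, so $E_1(f,v)=\ip gv$. We have
\[\tilde u-v=(1-\chi)\tilde u+\chi\sum\nolimits'\psi_Q\big(\tilde u-c_Q(\tilde u)\big)+\chi(1-\omega)(\tilde u-\Pi\tilde u).\]
The last term is pointwise orthogonal to $f$ and $g$, and its gradient is pointwise orthogonal to $\nabla f$. The first two terms have $H^1$ norm at most $\ell^C$, by $|\tilde u|\le1$, \eqref{cutoff} and \eqref{P2}. On their supports, $f$, $\nabla f$ and $g$ are negligible in $L^2$, by \eqref{cutoff} and \eqref{edecay}. So $E_1(f,\tilde u)-\ip g{\tilde u}$ is negligible. Expanding $\cJ(\tilde u)$ about $f$ gives
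\begin{equation}\label{expand}
\cJ_r(u)=\cJ(f)+E_1(\tilde u-f)+\mathcal D(u)+\text{negligible}.
\end{equation}
If $d=1$, we are done. In general, Lemma \ref{upper} now shows that
\begin{equation}\label{small}
E_1(\tilde u-f)+\mathcal D(u)\le\ell^C/L.
\end{equation}

\smallskip\noindent\emph{Step 2: slices.} This time take $M=L^\varepsilon$, where $\varepsilon>0$ will be small. The exponents $C$ below do not depend on $\varepsilon$. Let
\[\cY'=\{y\in\cY:|y|\le\ell^3,\ \dist(y,Z_r)\ge M^{-1/2q}\}.\]
For $y\in\cY'$ the parameters are generic and \eqref{fuzz} holds. By (S4), the rest of $\cY$ contributes at most $\ell^CM^{-1/2q}$ to $B(f)$.

For the rest of this step and the next we use lattice units, writing $\tilde u(x)$ for $\tilde u(x/r)$. Let $N_y=\{ry+z:z\perp T_y\cY,\ |z|\le\delta r\}$. Each page $i\in I_d$ containing $y$ meets $N_y$ in a disc. Put
\[e_0(y)=\sum_iw_i\int_{N_y\cap V_i}|\nabla\tilde u_i|^2.\]
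Let $e(y)$ be the sum of three terms: $e_0(y)$; the squared increments of $u$ over all edges of $\Gamma^+$ within distance $CM$ of $N_y$; and the maximum of $u^2$ over the vertices of higher pages within that distance. By \eqref{edecay},
\begin{equation}\label{e0}
\int_{\cY'}e_0\,dy\le E(\tilde u-f)+\text{negligible},
\end{equation}
where the right side is in the original units. We claim that
\begin{equation}\label{e1}
\int_{\cY'}e\,dy\le M^C/L.
\end{equation}
Each edge is counted for a set of $y$ of measure at most $C(M/r)^{d-2}$. So the increments are controlled by (D1), (D2), \eqref{edecay} and \eqref{small}. For the maximum, choose a vertex attaining it for each $y$. The image of $r^{d-2}dy$ under this choice gives a ball of radius $s\ge1$ mass at most $C(Ms)^{d-2}$. Apply Lemma \ref{trace}(a) with $k=d-2$, followed by (D1) and \eqref{small}. This proves \eqref{e1}.

If $x\in N_y\cap S_{ij}^M$, the two ends of a chain are joined near $x$ by a path of length at most $CM$. Therefore
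\begin{equation}\label{soft}
|\tilde u_i(\pr_ix)-\tilde u_j(\pr_jx)|\le M^Ce(y)^{1/2}.
\end{equation}
We also have $|\nabla\tilde u_i|\le Ce(y)^{1/2}$ on $N_y\cap V_i$.

\smallskip\noindent\emph{Step 3: a potential on the network.} Give the root of page $i$ the value $\xi_i(y)$, the mean of $\tilde u_i$ over $N_y\cap V_i$. Give a node $(i,\zeta,a)$ with $a<1$ the mean of $\tilde u_i$ over the circle of radius $r^a$ about $\pr_i\zeta$ in this disc. By Lemma \ref{trace}(c) and \eqref{fuzz}, another choice of $\zeta$ for the same node changes the value by at most $C\ell^2e^{1/2}$.

Shorted nodes receive nearly equal values. Suppose $(i,\zeta,a)$ is shorted to $(j,\zeta,a)$, or to the ground, by a piece $K$. Let $x_0\in K$ be nearest to $\zeta$, and put $s_*=\min\{\frac12\diam K,r^a\}$. Since $K$ is connected, it contains a point $x(s)$ at each distance $s\le s_*$ from $x_0$. Take $s$ uniform in $[0,s_*]$. Let $\nu_i$ be the law of $\pr_ix(s)$ plus an independent uniform point of the unit disc. The projection moves points of $K$ by at most $M$, so $\nu_i$ gives a ball of radius $\rho$ mass at most $CM\rho/(1+s_*)$. By \eqref{fuzz} and Lemma \ref{trace}(c), $\int\tilde u_i\,d\nu_i$ is within $C\ell^2e^{1/2}$ of the value at $(i,\zeta,a)$. The same holds for $j$. By \eqref{soft}, the two values differ by at most $M^Ce^{1/2}$.

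To the edge from $(i,\zeta,a_k)$ to $(i,\zeta,a_{k+1})$ associate the annulus
\[\{x\in N_y\cap V_i:\ \delta^{-2}r^{a_k}<|x-\pr_i\zeta|<\delta^2r^{a_{k+1}}\}.\]
By \eqref{fuzz}, the annuli of distinct edges of one tree are disjoint. By Cauchy--Schwarz along radii, the energy in this annulus is at least $2\pi w_i/((a_{k+1}-a_k)L)$ times the squared difference of the means on its two boundary circles. By Lemma \ref{trace}(c), these means are within $C\ell^2e^{1/2}$ of the values at the ends of the edge.

Now change the values at heights below $1$ by at most $M^Ce^{1/2}$, so that all shorts are respected. The triangle inequality for the energy of the network gives
\begin{equation}\label{slice}
b_y(\xi(y))^{1/2}\le\big(Le_0(y)\big)^{1/2}+M^Ce(y)^{1/2}.
\end{equation}

\smallskip\noindent\emph{Step 4: integration.} By Lemma \ref{trace}(b) applied to $\tilde u-f$, together with \eqref{small} and Lemma \ref{decay}, the norm of $\xi-f$ in $L^2(\cY')$ is at most $\ell^CL^{-1/2}$. Take $L^2(\cY')$ norms in \eqref{slice} and use \eqref{e0} and \eqref{e1}. We obtain
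\[\Big(\int_{\cY'}b_y(f(y))\,dy\Big)^{1/2}\le\big(LE_1(\tilde u-f)\big)^{1/2}+M^CL^{-1/2}.\]
Fix $\varepsilon$ so that $M^C\le L^{1/4}$. Then
\[LE_1(\tilde u-f)\ge B(f)-\ell^C\big(L^{-1/4}+L^{-\varepsilon/2q}\big),\]
and \eqref{expand} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{resolvent}]
Lemmas \ref{upper} and \ref{lower} bound the first term. They also give
\[\|\hat u^\flat-R_rg\|^2\le\cN(\hat u-u)=\cJ_r(\hat u)-\cJ_r(u)\le2L^{-1-\eta}.\]
Since $\|\hat u^\flat-Rg\|$ is negligible, the theorem follows with a smaller $\eta$.
\end{proof}

\section{General heat kernel asymptotics}\label{general}

We now consider all levels together. Let
\[\alpha=\min_\cC\alpha_\cC,\]
and call a chamber \emph{extremal} if $\alpha_\cC=\alpha$. Define a matrix indexed by the extremal chambers by
\[\bB_{\cC\cC'}=B(h_\cC,\Phi_{\cC'})=\int_\cY b_y\big(h_\cC(y),h_{\cC'}(y)\big)\,e^{-|y|^2/4}\,dy.\]
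Entries between different levels are zero. The matrix $\bB$ is symmetric and positive semidefinite. Let $\lambda$ be its least eigenvalue, let $s$ be the multiplicity of $\lambda$, and set
\[\beta=4\lambda.\]
For a vector $e$ indexed by the extremal chambers, write $\Phi_e=\sum e_\cC\Phi_\cC$.

\begin{theorem}\label{main}
Assume (G1)--(G3). There are linearly independent positive harmonic functions $H_1,\dots,H_s$ on $\Gamma$ and an orthonormal basis $e_1,\dots,e_s$ of $\ker(\bB-\lambda)$ such that the following hold as $n\to\infty$.
\begin{enumerate}
\item For all $x,y\in\Gamma$,
\[p(n,x,y)\sim\frac{1}{n^\alpha(\log n)^\beta}\sum_{j=1}^sH_j(x)H_j(y).\]
\item For all $x\in\Gamma$,
\[n^{\alpha/2}(\log n)^{\beta/2}\,J_{\sqrt n}\,p(n,x,\cdot)\longrightarrow\sum_{j=1}^sH_j(x)\Phi_{e_j}\quad\text{in }\cH.\]
\end{enumerate}
\end{theorem}

\begin{remark}
By part (1), the numbers $\alpha$, $\beta$ and $s$ do not depend on the choice of strata or marked points. Part (1) also shows that the ratios $p(n,x,y)/p(n,o,o)$ converge, which is false for general graphs \cite{Kozma}.
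\end{remark}

\begin{proof}
Throughout, $h$ and $\Phi_t$ stand for $h_\cC$ and $\Phi_{\cC',t}$, where $\cC,\cC'$ are extremal.

\smallskip\noindent\emph{Step 1: resolvents.} Write $\Delta_r=R_r-R$. Let $g$ be one of the functions $\partial_t^k\Phi_t$, with $k\le2$ and $1\le t\le4$. We claim that for some $\kappa\in(0,\kappa_0/2)$ and $\eta\in(0,1)$,
\begin{equation}\label{res}
\|\Delta_rg\|_\kappa^2+\|\Delta_rh\|_{-\kappa}^2+\Big|\ip h{\Delta_rg}+\frac{B(h,Rg)}L\Big|\le CL^{-1-\eta}.
\end{equation}
By Lemma \ref{weights}, truncating $g$ and $h$ to $B(0,\ell^2)$ changes each term negligibly. The truncations are bounded by $\ell^C$, so Theorem \ref{resolvent} applies to them. This gives the bound on $\Delta_rh$. For $\Delta_rg$, interpolate between the unweighted bound and $\|\Delta_rg\|_{\kappa_0}\le C$, taking $\kappa$ small.

If the two levels agree, the last term is handled by polarization. If they differ, we use the maximum principle. When $d'<d$, it shows that $R_r$ maps a function of level $d$ bounded by $1$ to a function bounded by $r^{(d'-d)/2}$ on level $d'$. Since $R_r$ is symmetric, the last term is then negligible. This proves \eqref{res}.

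\smallskip\noindent\emph{Step 2: semigroups.} Let $D_t=P_t^r-P_t$. Differentiating $P^r_{t-t'}R_rRP_{t'}$ in $t'$, as in the proof of the Trotter--Kato theorem \cite[Chapter IX]{Kato}, gives the first of the identities
\[R_rD_tR=\int_0^tP_{t-t'}^r\Delta_rP_{t'}\,dt',\qquad D_tR^2=R_rD_tR+\Delta_rP_tR-P_t^r\Delta_rR.\]
The second is a direct computation. Now $h=R^2h$ and $\Phi_t=R^2(1-\partial_t)^2\Phi_t$. So \eqref{res} yields
\begin{equation}\label{first}
\|D_t\Phi_1\|_\kappa+\|D_th\|_{-\kappa}\le CL^{-(1+\eta)/2}\qquad(0\le t\le3).
\end{equation}
Put $g_t=(1-\partial_t)\Phi_t$, so that $Rg_t=\Phi_t$. Write $h=R_rh-\Delta_rh$. By \eqref{res} and \eqref{first}, up to errors $O(L^{-1-\eta})$,
\[\ip h{D_1\Phi_1}=\int_0^1\ip{P^r_{1-t}h}{\Delta_rg_{1+t}}\,dt=\int_1^2\ip h{\Delta_rg_t}\,dt=-\frac1L\int_1^2B(h,\Phi_t)\,dt.\]
By homogeneity, $B(h,\Phi_t)=\bB_{\cC\cC'}/t$. Hence
\begin{equation}\label{second}
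\ip h{D_1\Phi_1}=-\frac{\log2}L\,\bB_{\cC\cC'}+O(L^{-1-\eta}).
\end{equation}

\smallskip\noindent\emph{Step 3: the dyadic maps.} Let $r_k=2^{k/2}$. On the space $\mathcal X=\{v:\|v\|_\kappa<\infty\}$, define
\[T_k=2^{\alpha/2}U_{\sqrt2}\,J_{r_k}\cK^{2^k}J_{r_k}^*,\qquad T=2^{\alpha/2}U_{\sqrt2}\,P_1.\]
The functions $v_k=2^{k\alpha/2}J_{r_k}p(2^k,x,\cdot)$ satisfy $v_{k+1}=T_kv_k$. By laziness and the spectral theorem,
\begin{equation}\label{poisson}
\|\cK^m-e^{-m(1-\cK)}\|\le C/m.
\end{equation}
Interpolating with Lemma \ref{weights}, we may replace $J_{r_k}\cK^{2^k}J_{r_k}^*$ by $P_1^{r_k}$ in $T_k$ at a cost $O(2^{-k/2})$ in norm.

We claim that $T_k\to T$ in norm. First, $R_r\to R$ strongly on $\cH$. On $\cH_\infty$ this follows from Theorem \ref{resolvent}. If $\cN(u)$ is bounded, summing \eqref{P2} over $Q$ gives $\|\chi(\tilde u-\Pi\tilde u)\|\to0$ on each level. So all weak limits of $R_rg$ lie in $\cH_\infty$. For $g\perp\cH_\infty$ we get $\|R_rg\|^2\le\ip g{R_rg}\to0$. Since $P_1^r$ and $P_1$ are the same continuous function of $R_r$ and $R$, we also have $P_1^r\to P_1$ strongly.

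Now let $f_k$ be bounded in $\mathcal X$ and weakly convergent. Then $P_1^{r_k}f_k$ and $P_1f_k$ have the same weak limit. They have bounded energies, so they converge in $L^2_{\mathrm{loc}}$ by Rellich's theorem, applied to the interpolants in the discrete case. They are bounded in $\mathcal X$, so they converge for $\|\cdot\|_{\kappa/\sqrt2}$. Since $\|U_{\sqrt2}v\|_\kappa=\|v\|_{\kappa/\sqrt2}$, the claim follows. The same argument shows that $T$ is compact.

For every chamber, Lemma \ref{cone} gives
\[T\Phi_\cC=2^{(\alpha-\alpha_\cC)/2}\Phi_\cC,\qquad T^*h_\cC=2^{(\alpha-\alpha_\cC)/2}h_\cC.\]
So $\mathcal X$ is the direct sum of the span of the extremal $\Phi_\cC$, on which $T$ is the identity, and the invariant space $\mathcal X'$ of functions orthogonal to the extremal $h_\cC$. Suppose $Tv=zv$ with $v\in\mathcal X'$ and $|z|\ge1$. Then $v\in\cH_\infty$ and $|v|\le T|v|$. Pairing with $h_\cC$ shows that $v$ vanishes on the chambers that are not extremal, and that $|Tv|=T|v|$ on the others. As $T$ is positivity improving on each chamber, $v$ has constant argument on each. Orthogonality to $h_\cC$ now forces $v=0$. Thus $T$ has spectral radius less than $1$ on $\mathcal X'$. We give $\mathcal X'$ an equivalent norm in which $T$ is a strict contraction.

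\smallskip\noindent\emph{Step 4: iteration.} Let $v_{k+1}=T_kv_k$ be any orbit in $\mathcal X$, starting at a large time $k_0$. Write $v_k=\Phi_{a_k}+v_k'$ with $v_k'\in\mathcal X'$, and put $\varepsilon_k=k^{-(1+\eta)/2}$. At $r=r_k$ we have $(\log2)/L=2/k$. So \eqref{first}, \eqref{second} and Step 3 give, for some $\vartheta<1$,
\begin{align*}
a_{k+1}&=\Big(1-\frac{2\bB}k\Big)a_k+O\big(\varepsilon_k^2|a_k|+\varepsilon_k\|v_k'\|\big),\\
\|v_{k+1}'\|&\le\vartheta\|v_k'\|+C\varepsilon_k|a_k|.
\end{align*}
For a large constant $C'$, the quantity $k^{2\lambda}(|a_k|+C'\varepsilon_k\|v_k'\|)$ grows at each step by a factor at most $1+C\varepsilon_k^2$. Since $\sum\varepsilon_k^2<\infty$, the vectors $A_k=k^{2\lambda}a_k$ are bounded. It follows that $k^{2\lambda}\|v_k'\|=O(\varepsilon_k)$ and
\[A_{k+1}=\Big(1-\frac{2(\bB-\lambda)}k\Big)A_k+O(\varepsilon_k^2).\]
The component of $A_k$ in $\ker(\bB-\lambda)$ therefore converges, and the orthogonal component tends to zero. Thus $k^{2\lambda}v_k$ converges to an element of
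\[\mathcal S=\{\Phi_e:e\in\ker(\bB-\lambda)\},\]
which depends linearly and continuously on $v_{k_0}$.

If $v_{k_0}=\Phi_e\in\mathcal S$, the same estimates give $\lim A_k=k_0^{2\lambda}\big(e+O(k_0^{-\eta}|e|)\big)$, with a constant independent of $k_0$. So for large $k_0$ the map $v_{k_0}\mapsto\lim k^{2\lambda}v_k$ is onto $\mathcal S$.

\smallskip\noindent\emph{Step 5: conclusion.} Let $\Psi_n^x$ be the left side in part (2). By Step 4, it converges along $n=2^k$ to some $\Psi^x\in\mathcal S$. For general $n$, write $n=(1+t)2^k$ with $1\le t\le3$. Then
\[J_{\sqrt n}\,p(n,x,\cdot)=U_{\sqrt{1+t}}\,\big(J_{r_k}\cK^{t2^k}J_{r_k}^*\big)\,J_{r_k}p(2^k,x,\cdot),\]
and $U_{\sqrt{1+t}}P_t=(1+t)^{-\alpha/2}$ on $\mathcal S$. By \eqref{first} and \eqref{poisson}, $\Psi_n^x\to\Psi^x$ in $\cH$ along all $n$.

The functions $\Psi^x$, $x\in\Gamma$, span $\mathcal S$. Indeed, the surjection in Step 4 factors through $J_{r_{k_0}}J_{r_{k_0}}^*$. So its values on the functions $J_{r_{k_0}}1_{\{x\}}$ span $\mathcal S$. The orbit of such a function is a fixed multiple of $2^{k\alpha/2}J_{r_k}p(2^k-2^{k_0},x,\cdot)$, whose normalized limit is a multiple of $\Psi^x$.

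Since $T_k$ preserves positivity, \eqref{second} shows that the off-diagonal entries of $\bB$ are nonpositive. By the Perron--Frobenius theorem for each irreducible block, $\ker(\bB-\lambda)$ has an orthonormal basis $e_1,\dots,e_s$ of nonnegative vectors with disjoint supports. Write $\Psi^x=\sum_jH_j(x)\Phi_{e_j}$. The $H_j$ are nonnegative, and they are linearly independent by the previous paragraph. The identity $p(n+1,x,\cdot)=\sum_z\cK(x,z)p(n,z,\cdot)$ shows that they are harmonic. As $\Gamma$ is connected, they are positive. This proves (2).

For (1), write $p(n,x,y)=\ip{J_rp(n_1,x,\cdot)}{J_rp(n_2,y,\cdot)}$ with $n_1=\lfloor n/2\rfloor$, $n_2=n-n_1$ and $r=\sqrt{n_1}$. By (2),
\[(n/2)^\alpha(\log n)^\beta p(n,x,y)\longrightarrow\ip{\Psi^x}{\Psi^y}.\]
Finally, $\|\Phi_\cC\|^2=2^{-\alpha}$ for extremal $\cC$, so the limit is $2^{-\alpha}\sum_jH_j(x)H_j(y)$.
\end{proof}

\section{Example: Gluing along coordinate sublattices}\label{coordsec}

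Suppose the pages are coordinate sublattices of $\Z^N$ with the lazy SRW, each spine is a union of coordinate sublattices, there is no killing, and $\Gamma$ is connected. Let $d$ be the least dimension of a page. For each coordinate subspace $Y$ of dimension $d-2$, let $\Pi_Y$ be the orthogonal projection of $\R^{I_d}$ whose kernel consists of the vectors $\xi$ such that
\[\xi_i=\xi_j\quad\text{whenever }i\in I_d\text{ and }Y\subset S_{ij}.\]
Here $\xi_j$ is read as $0$ if $d_j>d$.

\begin{cor}\label{coord}
Assume that $d\ge2$ and that every spine $\Sigma_{ij}$ with $i\in I_d$ has dimension at most $d-2$. Then Theorem \ref{main} holds with
\[\alpha=\frac d2,\qquad\beta=2\,\lambda_{\min}\Big(\sum_Y\Pi_Y\Big).\]
\end{cor}

\begin{proof}
Level $d$ has no walls. Its chambers are its pages, with $\gamma=0$ and $h^2=w^{-1}(4\pi)^{-d/2}$, where $w$ is their common weight. All other chambers have $\alpha_\cC>d/2$.

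Near a generic point of $Y$, the set $S_{ij}^M$ is either empty or the $M$-neighborhood of $Y$. So the tree of each page containing $Y$ is a path of total conductance $2\pi w$, and all shorts are at height $0$. Hence $b_y(\xi)=2\pi w|\Pi_Y\xi|^2$. Since $\int_Ye^{-|y|^2/4}dy=(4\pi)^{(d-2)/2}$, we get $\bB=\frac12\sum_Y\Pi_Y$.
\end{proof}

For the cross in the introduction, the two axes give
\[\sum_Y\Pi_Y=\frac12\begin{pmatrix}1&-1\\-1&1\end{pmatrix}+\begin{pmatrix}0&0\\0&1\end{pmatrix}.\]
The least eigenvalue is $1-\sqrt2/2$, and it is simple. This proves \eqref{cross}. For the cross of $\Z^4$, $\Z^5$ and $\Z^6$ in \cite{book}, every $\Pi_Y$ vanishes, and $p(n,x,y)\sim H(x)H(y)\,n^{-2}$.

Now take pages $\Z^{D_1},\dots,\Z^{D_l}$ glued along a common $\Z^k$. If $\min D_i\ge k+3$, then $\alpha=\frac12\min D_i$ and $\beta=0$, in agreement with the estimates of \cite{book}. If $\min D_i=k+2$, then $\alpha=(k+2)/2$. In this case $\beta=0$ when all the $D_i$ are equal, and $\beta=2$ otherwise.

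\section{Further examples}\label{further}

\begin{example}[A spine of codimension one]
Glue $\Z^{k+1}$ to $\Z^D$ along $\Z^k$, where $D\ge k+2$. The spine is an absorbing wall for the smaller page. It cuts that page into two half-spaces, each with $\gamma=1$. The larger page is a single chamber with $\gamma=0$. Hence $\alpha=\frac12\min\{k+3,D\}$ and $\beta=0$. When $D=k+2$, it is the larger page that determines the decay.
\end{example}

\begin{example}[Gluing along a paraboloid]
Glue $\Z^3$ to $\Z^4$ along the lattice points of the solid $\{x\in\R^3:x_1\ge0,\ x_2^2+x_3^2\le x_1^{2a}\}$, with $a\in(0,1)$ rational. Its cone at infinity is a ray. So $\Z^3$ gives the only extremal chamber, and $\alpha=3/2$. Along the ray, the slice has one piece, of height $a$. The network joins the root to the ground with conductance $2\pi w/(1-a)$. Thus
\[\beta=4\cdot\frac{2\pi w}{1-a}\cdot\frac1{w(4\pi)^{3/2}}\int_0^\infty e^{-y^2/4}\,dy=\frac1{1-a}.\]
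These graphs all have the same scaling limit, so $\beta$ cannot be read from that limit.
\end{example}

\begin{example}[Adding diagonals changes the exponent]\label{diag}
Glue $\Z^2$ to $\Z^4$ along the union of the nonnegative $x_1$- and $x_2$-axes. With $\Z^4$ and the two sectors of $\Z^2$ regarded as pages, this graph is book-like in the sense of \cite{book}. The sectors are not $S$-transient.

The chambers of level $2$ are sectors of angles $\pi/2$ and $3\pi/2$ with absorbing sides. By \eqref{gamma}, a sector of angle $\phi$ has $\alpha_\cC=1+\pi/\phi$. The chamber of level $4$ has $\alpha_\cC=2$. Thus $\alpha=5/3$, and $\beta=0$ because $h_\cC$ vanishes at the origin.

Now add the edges $\{x,x+(1,1)\}$ to $\Z^2$ and take the lazy SRW on this page. The covariance becomes a multiple of $\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$. In the scalar product of (G1), the two axes meet at angle $2\pi/3$. The larger sector has angle $4\pi/3$, so $\alpha=7/4$. The identity map is a quasi-isometry between the two graphs, and their vertex weights are comparable. Yet their heat kernels at the origin $o$ satisfy
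\[p(n,o,o)\sim c\,n^{-5/3}\qquad\text{and}\qquad p'(n,o,o)\sim c'\,n^{-7/4}.\]
\end{example}

\begin{remark}
Some hypothesis like (G2) is necessary. In Example \ref{diag}, without diagonals, glue only along a subset $\Sigma\ni o$ of the two half-axes. If $\Sigma$ is finite, Theorem \ref{main} gives $(\alpha,\beta)=(1,2)$. If $\Sigma$ is cofinite, it gives $(\alpha,\beta)=(5/3,0)$. Since $p(n,o,o)$ depends only on the part of $\Sigma$ within distance $n$ of $o$, we can alternate between the two choices on sufficiently long annuli. For the resulting spine, $-\log p(n,o,o)/\log n$ has both $1$ and $5/3$ as limit points.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BS} R. Ba\~nuelos and R. G. Smits. Brownian motion in cones. \emph{Probab. Theory Related Fields}, 108:299--319, 1997.

\bibitem{BL} Z. Benzaid and D. A. Lutz. Asymptotic representation of solutions of perturbed systems of linear difference equations. \emph{Stud. Appl. Math.}, 77:195--221, 1987.

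\bibitem{BCR} J. Bochnak, M. Coste, and M.-F. Roy. \emph{Real algebraic geometry}. Springer, 1998.

\bibitem{BKL} J. Bricmont, A. Kupiainen, and G. Lin. Renormalization group and asymptotics of solutions of nonlinear parabolic equations. \emph{Comm. Pure Appl. Math.}, 47:893--922, 1994.

\bibitem{Carne} T. K. Carne. A transmutation formula for Markov chains. \emph{Bull. Sci. Math.}, 109:399--405, 1985.

\bibitem{CF} I. Chavel and E. A. Feldman. Spectra of manifolds less a small domain. \emph{Duke Math. J.}, 56:399--414, 1988.

\bibitem{CL} Z.-Q. Chen and S. Lou. Brownian motion on some spaces with varying dimension. \emph{Ann. Probab.}, 47:213--269, 2019.

\bibitem{multi} P. Collet, M. Duarte, S. Mart\'inez, A. Prat-Waldron, and J. San Mart\'in. Asymptotics for the heat kernel in multicone domains. \emph{J. Funct. Anal.}, 270, 2016. arXiv:1501.04595.

\bibitem{CMP} J. T. Cox, M. Merle, and E. Perkins. Coexistence in a two-dimensional Lotka--Volterra model. \emph{Electron. J. Probab.}, 15:1190--1266, 2010.

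\bibitem{trans} E. Dautenhahn and L. Saloff-Coste. Hitting probabilities and uniformly $S$-transient subgraphs. \emph{Electron. J. Probab.}, 29:Paper No. 80, 2024.

\bibitem{FK} E. Dautenhahn and L. Saloff-Coste. Faber--Krahn inequality and heat kernel estimates on glued graphs. \emph{Electron. J. Probab.}, 31, 2026. arXiv:2503.19256.

\bibitem{book} E. Dautenhahn and L. Saloff-Coste. Heat kernel estimates on book-like graphs. arXiv:2603.04617, 2026.

\bibitem{DW} D. Denisov and V. Wachtel. Random walks in cones. \emph{Ann. Probab.}, 43:992--1044, 2015.

\bibitem{vdD} L. van den Dries. \emph{Tame topology and o-minimal structures}. Cambridge University Press, 1998.

\bibitem{GI} A. Grigor'yan and S. Ishiwata. Heat kernel estimates on a connected sum of two copies of $\R^n$ along a surface of revolution. \emph{Global and Stochastic Analysis}, 2:29--65, 2012.

\bibitem{GIS} A. Grigor'yan, S. Ishiwata, and L. Saloff-Coste. Heat kernel estimates on connected sums of parabolic manifolds. \emph{J. Math. Pures Appl.}, 113:155--194, 2018.

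\bibitem{ends} A. Grigor'yan and L. Saloff-Coste. Heat kernel on manifolds with ends. \emph{Ann. Inst. Fourier}, 59:1917--1997, 2009.

\bibitem{Kato} T. Kato. \emph{Perturbation theory for linear operators}. Springer, second edition, 1976.

\bibitem{KMM} V. Kozlov, V. Maz'ya, and A. Movchan. \emph{Asymptotic analysis of fields in multi-structures}. Oxford University Press, 1999.

\bibitem{Kozma} G. Kozma. A graph counterexample to Davies' conjecture. arXiv:1111.4593.

\bibitem{KZ} D. Krej\v{c}i\v{r}\'ik and E. Zuazua. The Hardy inequality and the heat equation in twisted tubes. \emph{J. Math. Pures Appl.}, 94:277--303, 2010.

\bibitem{KL} T.-C. Kuo and Y. C. Lu. On analytic function germs of two complex variables. \emph{Topology}, 16:299--310, 1977.

\bibitem{Kur} K. Kurdyka. On a subanalytic stratification satisfying a Whitney property with exponent 1. In \emph{Real algebraic geometry (Rennes, 1991)}, Lecture Notes in Math. 1524, pages 316--322. Springer, 1992.

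\bibitem{Lawler} G. F. Lawler. \emph{Intersections of random walks}. Birkh\"auser, 1991.

\bibitem{Maz} V. Maz'ya. \emph{Sobolev spaces}. Springer, second edition, 2011.

\bibitem{Ooi} T. Ooi. Heat kernel estimates on spaces with varying dimension. \emph{Tohoku Math. J.}, 74:165--194, 2022.

\bibitem{YC} Y. Yomdin and G. Comte. \emph{Tame geometry with application in smooth analysis}. Lecture Notes in Math. 1834. Springer, 2004.

\bibitem{ZG} A. Zatorska-Goldstein. Very weak solutions of nonlinear subelliptic equations. \emph{Ann. Acad. Sci. Fenn. Math.}, 30:407--436, 2005.

\end{thebibliography}

\end{document}
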